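\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\addtocounter{section}{-1}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\tv}{\mathbf t}
\newcommand{\eps}{\epsilon}
\newcommand{\gl}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Spectral scales and hyperbolic potentials]{Spectral scales, hyperbolic potentials and commutativity in finite von Neumann algebras}
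\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given self-adjoint operators $b_1,b_2$ in a finite von Neumann algebra with Fuglede--Kadison determinant $\Delta$, form the function $\log\Delta(z_0+z_1b_1+z_2b_2)$ on $\C^3$. We show that the functions which arise are exactly the normalized, logarithmically homogeneous plurisubharmonic functions that are invariant under conjugation and real rooted. This is a Helton--Vinnikov theorem for finite von Neumann algebras, and the representation holds at every point of $\C^3$. We use it to settle, for pairs, the problem of Akemann and Anderson of recognizing commutativity from the {\bf spectral scale} $B$. Every pair with scale $B$ commutes if and only if $B$ is a zonoid and a potential formed from the slopes of $B$ has only one homogeneous plurisubharmonic extension. The condition can often be checked directly. For example, a normal operator with spectrum on a $C^2$ Jordan curve shares its scale with a non-normal operator if and only if its spectral distribution dominates a positive multiple of arc length.
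\end{abstract}

\maketitle

\section{Introduction}

In \cite[\S1]{AA}, Akemann and Anderson single out as a major problem the search for a condition on the spectral scale that is equivalent to commutativity of the operators defining it. We solve this problem for two operators by first determining all Fuglede--Kadison determinants of their pencils. We start with the notation and with what is already known.

\begin{notation}
By an {\bf $n$-tuple} we mean a family $b=(b_1,\dots,b_n)$ of self-adjoint elements of a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. The algebra may vary with the tuple. We write $N$ for the von Neumann algebra generated by $1$ and the $b_i$'s, and $b_\tv=\sum t_ib_i$ for $\tv\in\R^n$. The {\bf spectral scale} of $b$, introduced in \cite{AAW}, is the compact convex set
\[
B=\{(\tau(a),\tau(b_1a),\dots,\tau(b_na)):a\in M,\ 0\le a\le1\}.
\]
\begin{enumerate}
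\item $\D$ is the open unit disc, $\T$ is the unit circle and $m$ is normalized arc length on $\T$. We abbreviate ``plurisubharmonic'' to {\bf psh}.
\item The Fuglede--Kadison determinant of $a\in M$ is given by
\[
\log\Delta(a)=\inf_{\eps>0}\tfrac12\tau(\log(a^*a+\eps^2)).
\]
\item For $z=(z_0,\dots,z_n)\in\C^{n+1}$ and $x\in\R^n$ put $\ell_z(x)=z_0+\sum z_ix_i$. The {\bf potentials} of a tuple $b$ and of a compactly supported probability measure $\mu$ on $\R^n$ are
\[
u_b(z)=\log\Delta\Big(z_0+\sum z_ib_i\Big),\qquad u_\mu(z)=\int\log|\ell_z|\,d\mu .
\]
\item Let $f_\tv(x)=\min\{\langle\tv,y\rangle:(x,y)\in B\}$ for $0\le x\le 1$. This is the lower boundary of a planar shadow of $B$. The {\bf potential of $B$} is the function on $\R^{n+1}$ given by
\[
u_B(s,\tv)=\int_0^1\log|s+f_\tv'(x)|\,dx .
\]
\item A function $u$ on $\C^{n+1}$ is {\bf homogeneous} if $u(\gl z)=u(z)+\log|\gl|$ for $\gl\in\C$, and {\bf symmetric} if $u(\bar z)=u(z)$. An {\bf extension} of $u_B$ is a homogeneous psh function on $\C^{n+1}$ that equals $u_B$ on $\R^{n+1}$.
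\item A {\bf zonoid} is a limit of finite sums of line segments. Equivalently, some translate of it has support function $\int|\langle z,y\rangle|\,d\sigma(y)$, with $\sigma$ a finite positive measure on the unit sphere.
\item When $n=2$ we identify $\R^2$ with $\C$ and write $c=b_1+ib_2$. Thus $N$ is abelian exactly when $c$ is normal.
\end{enumerate}
\end{notation}

The results of \cite{AA} on commutativity are as follows.

\begin{theorem}
$B$ has finitely many extreme points if and only if $N$ is abelian and finite dimensional. If $B$ has countably many extreme points, then $N$ is abelian.
\end{theorem}

In general a commuting and a noncommuting tuple can have the same scale (Example \ref{haar}). It is easy to see that a scale comes from {\em some} commuting tuple exactly when it is a zonoid (Lemma \ref{zonoid}). The real problem is therefore to find the scales that {\bf force commutativity}, in the sense that {\em every} tuple with that scale commutes. To do this one must be able to construct operators from geometric data, and our first theorem provides the means.

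\begin{definition}
A {\bf hyperbolic potential} is a homogeneous, symmetric psh function $u$ on $\C^{n+1}$, with $u(1,0,\dots,0)=0$, which is {\bf real rooted}: there is an $R>0$ such that, for every unit vector $\tv\in\R^n$, the function $\gl\mapsto u(\gl,\tv)$ is harmonic on $\C\setminus[-R,R]$.
\end{definition}

If $p$ is a real form of degree $d$ with $p(1,0,\dots,0)=1$, then $\frac1d\log|p|$ is a hyperbolic potential exactly when $p$ is hyperbolic with respect to $(1,0,\dots,0)$. In three variables such a form equals $\det(z_0+z_1b_1+z_2b_2)$ for real symmetric matrices $b_1,b_2$. This is the theorem of Helton and Vinnikov \cite{HV}, which proves the Lax conjecture \cite{LPR}. Here is its counterpart for finite von Neumann algebras.

\begin{theorem}\label{A}
A function $u$ on $\C^3$ is a hyperbolic potential if and only if there is a pair $(b_1,b_2)$ such that
\[
u(z)=\log\Delta(z_0+z_1b_1+z_2b_2)\quad\text{for every }z\in\C^3 .
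\]
\end{theorem}

It yields the following solution of the commutativity problem.

\begin{theorem}\label{B}
If $B$ is the spectral scale of a pair, then the following statements hold.
\begin{enumerate}
\item The potentials of the pairs with scale $B$ are exactly the symmetric extensions of $u_B$.
\item $B$ forces commutativity if and only if $B$ is a zonoid and $u_B$ has exactly one extension.
\end{enumerate}
\end{theorem}

For normal operators the condition in (2) detects closed curves in the spectrum, as the next result shows.

\begin{theorem}\label{C}
Let $B$ be the scale of a normal operator $c$ with spectral distribution $\mu$ and spectrum $K$.
\begin{enumerate}
\item If $K$ has empty interior and connected complement, then $B$ forces commutativity.
\item If $\mu$ dominates a positive multiple of arc length on some $C^2$ Jordan curve, then $B$ does not force commutativity.
\item Suppose $K$ is contained in a finite union of disjoint $C^2$ Jordan curves. Then $B$ forces commutativity if and only if there is none of these curves on which $\mu$ dominates a positive multiple of arc length.
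\end{enumerate}
\end{theorem}

Theorems \ref{A} and \ref{B} both fail for three operators (Example \ref{three}). For $n\ge3$ the condition in Theorem \ref{B}(2) remains sufficient, but we do not characterize the scales that force commutativity. There is, however, a simple test for every $n$ that uses one more coordinate: $N$ is abelian if and only if the scale of $(b_1,\dots,b_n,\sum b_i^2)$ is a zonoid (Corollary \ref{squares}).

The paper is divided as follows.

{\smallskip\narrower
\noindent$\bullet$ Examples and elementary facts (\S1 and \S2).

\noindent$\bullet$ Approximation of a hyperbolic potential by bordered Riemann surfaces (\S3).

\noindent$\bullet$ Operators built from such a surface, and a bound on their small singular values (\S4 and \S5).

\noindent$\bullet$ Proofs of Theorems \ref{A} and \ref{B} (\S6) and of Theorem \ref{C} (\S7).
\par\smallskip}

Let us explain where the difficulty lies. One might approximate $u$ by polynomials, represent these by matrices and pass to an ultraproduct. But $\Delta$ is only upper semicontinuous, and it can jump wherever the limiting pencil is not invertible. Those are the only points at which two pairs with the same scale can have different potentials, so the limit may lose exactly the information we need. Example \ref{haar} shows that this happens. We therefore use a particular representation, on the Hardy space of the universal cover of the approximating surface. The main step, Theorem \ref{wegner}, bounds its small singular values independently of the degree and genus of the surface.

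The closest earlier work is as follows. For matrices, the link between commutativity and the spectra of linear combinations goes back to Motzkin and Taussky \cite{MT}. Positivity of the operator valued Weyl calculus implies commutativity \cite{And,DK}, whereas $B$ sees only the trace of that calculus. Scales of commuting tuples are the lift zonoids of \cite{KM}, and noncommutative zonoids are studied in \cite{OC}. The distributions of the $b_\tv$'s for a pair have a positive integral representation, due to Hein\"avaara \cite{He} for matrices and to P\u aunescu, R\u adulescu and Thom \cite{PRT} for positive operators in finite von Neumann algebras. These are necessary conditions and do not construct operators.

Several of our tools are borrowed. Determinantal representations are obtained from function theory on the curve in \cite{Vi}, and from its Hardy space in \cite{AM,PS}. The trace on the universal cover is Atiyah's \cite{At}; it is applied to Toeplitz operators in \cite{NR}. Section 3 is in the spirit of Duval and Sibony \cite{DS}. Lemma \ref{douglas} is an equivariant form of Douglas's formula for the Dirichlet integral, and Lemma \ref{koszul} uses the Koszul complex as in H\"ormander's approach to the corona problem \cite{H3}.

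\section{Examples}

We use here two facts from \S2. Tuples have the same scale exactly when their operators $b_\tv$ have the same distributions, and a symmetric extension of $u_B$ is a hyperbolic potential.

\begin{example}\label{haar}
Let $c$ be a Haar unitary, and let
\[
c'=\begin{bmatrix}0&2\cos\theta\\0&0\end{bmatrix}\in M_2(L^\infty[0,\pi]),
\]
with the trace given by normalized Lebesgue measure. For each $\gl\in\T$, both $\re(\gl c)$ and $\re(\gl c')$ have the arcsine distribution. So a unitary and an operator of square zero have the same scale. By Theorem \ref{C}(3), a unitary shares its scale with a non-normal operator exactly when its distribution dominates a positive multiple of $m$.

This example also shows the danger in taking limits. If $c_d$ is the $d\times d$ nilpotent Jordan block, then $\re(\gl c_d)$ has eigenvalues $\cos(k\pi/(d+1))$, and the potentials of the $c_d$'s converge in $L^1_{\rm loc}$ to that of $c'$. The operators $c_d$ themselves converge in $*$-distribution to $c$.
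\end{example}

For the next example we need a calculation. Suppose that $b$ has the same scale as a commuting tuple with joint distribution $\mu$. Comparing coefficients in $\tau(b_\tv^k)=\int\langle\tv,x\rangle^kd\mu$ for $k=3,4$ gives
\begin{equation}\label{mom}
\tau(b_i^2b_j)=\int x_i^2x_j\,d\mu,\qquad
\tau(b_i^2b_j^2)=\int x_i^2x_j^2\,d\mu+\tfrac16\|[b_i,b_j]\|_2^2 .
\end{equation}
Indeed, $6\int x_i^2x_j^2\,d\mu=4\tau(b_i^2b_j^2)+2\tau(b_ib_jb_ib_j)$, while $\|[b_i,b_j]\|_2^2=2\tau(b_i^2b_j^2)-2\tau(b_ib_jb_ib_j)$.

\begin{example}\label{three}
For $\gl\ne0$ put
\[
\gamma(\gl)=\Big(\frac{\gl+\gl^{-1}}2,\ \frac{\gl-\gl^{-1}}{2i},\ \frac{(\gl+\gl^{-1})^2}4\Big).
\]
Let $\mu$ be the image of $m$ under $\gamma$, and let $B$ be the scale of the coordinate functions in $L^\infty(\mu)$. If a triple $b$ has scale $B$, then \eqref{mom} gives $\|b_3-b_1^2\|_2^2=\int(x_3-x_1^2)^2d\mu=0$. Hence $\tau(b_1^2b_2^2)=\tau(b_3b_2^2)=\int x_1^2x_2^2\,d\mu$, and so $[b_1,b_2]=0$. Thus $B$ forces commutativity.

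Now consider the following function, which is familiar from the theory of banded Toeplitz matrices \cite{SS}:
\[
u(z)=\inf_{r>0}\int_\T\log|\ell_z(\gamma(r\gl))|\,dm(\gl).
\]
It is homogeneous, and it is psh by Kiselman's minimum principle \cite{Ki}. The integral is convex in $\log r$ and is unchanged when $(z,r)$ is replaced by $(\bar z,1/r)$. So $u$ is symmetric, and for real $z$ the infimum is attained at $r=1$. Therefore $u$ is a symmetric extension of $u_B$. At $(0,1,i,0)$ we have $u=-\infty$ and $u_\mu=0$, so $u_B$ has two extensions. Further, a triple with potential $u$ would have scale $B$, would commute, and would thus have potential $u_\mu$. Hence $u$ is a hyperbolic potential on $\C^4$ that comes from no triple.
\end{example}

\section{Preliminary Results on Scales and Potentials}

We use the following properties of $\Delta$, from \cite{FK} and \cite{Br}. It is multiplicative and $\Delta(a^*)=\Delta(a)$. If $f$ is a holomorphic $M$-valued function, then $\log\Delta(f)$ is psh or identically $-\infty$. If $a$ is triangular with respect to projections $e_1,\dots,e_d$ with sum $1$, and $e_jae_j=\gl_je_j$, then $\Delta(a)=\prod|\gl_j|^{\tau(e_j)}$. Finally, each $a\in M$ has a {\bf Brown measure} $\mu_a$. This is a compactly supported probability measure on $\C$ with
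\[
\log\Delta(w-a)=\int\log|w-x|\,d\mu_a(x),\qquad\int|x|^2d\mu_a\le\tau(a^*a).
\]
We also use freely the fact that psh functions which agree almost everywhere are equal.

\begin{lemma}\label{laws}
If $b$ has scale $B$, then $u_b$ is a symmetric extension of $u_B$. Each of the following determines the other two: the scale $B$, the function $u_B$, and the distributions of the operators $b_\tv$.
\end{lemma}

\begin{proof}
We have $f_\tv(x)=\min\{\tau(b_\tv a):0\le a\le1,\ \tau(a)=x\}$, which is the integral over $[0,x]$ of the quantile function of $b_\tv$. So $f_\tv'$ has the distribution of $b_\tv$, and $u_B=u_b$ on $\R^{n+1}$. The other properties of $u_b$ follow from those of $\Delta$. The functions $f_\tv$ determine the slices of $B$, and hence $B$. The expansion of $u_B(s,\tv)$ for large $s$ gives the moments of $b_\tv$.
\end{proof}

\begin{lemma}\label{zonoid}
A scale $B$ is a zonoid if and only if it is the scale of a commuting tuple. The joint distribution $\mu$ of such a tuple is determined by $B$.
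\end{lemma}

\begin{proof}
After translating the center of $B$ to the origin, its support function is $\frac12\tau|s+b_\tv|$. If $b$ commutes this equals $\frac12\int|s+\langle\tv,x\rangle|\,d\mu$, so $B$ is a zonoid.

Conversely, suppose $\tau|s+b_\tv|=\int|\langle(s,\tv),y\rangle|\,d\sigma(y)$. For large $R$ the left side is linear on the cone $s>R|\tv|$. By the case of equality in the triangle inequality, for $\sigma$-almost every $y$ the functional $\langle\cdot,y\rangle$ does not change sign on this cone. This means that $y=y_0(1,x)$ with $|x|\le R$. If $\mu$ is the image of $|y_0|\sigma$ under $y\mapsto x$, then $\tau|s+b_\tv|=\int|s+\langle\tv,x\rangle|\,d\mu$. Differentiating twice in $s$, we find that $b_\tv$ has the distribution of $\langle\tv,\cdot\rangle$ in $L^\infty(\mu)$. These distributions determine the Fourier transform of $\mu$.
\end{proof}

We call $\mu$ the {\bf measure of} the zonoid $B$. Observe that $u_\mu$ is a symmetric extension of $u_B$.

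\begin{corollary}\label{squares}
$N$ is abelian if and only if the scale of $(b_1,\dots,b_n,\sum b_i^2)$ is a zonoid.
\end{corollary}

\begin{proof}
Necessity follows from Lemma \ref{zonoid}. Conversely, let $\mu$ be the measure of the larger scale. By \eqref{mom},
\[
0\le\int\Big(x_{n+1}-\sum_{i\le n}x_i^2\Big)^2d\mu=-\frac16\sum_{i,j\le n}\|[b_i,b_j]\|_2^2 .\qedhere
\]
\end{proof}

For matrices, an inequality related to part (1) of the next Lemma is noted in \cite[Remark B.6]{Lo}.

\begin{lemma}\label{max}
If $B$ is a zonoid with measure $\mu$ and $b$ has scale $B$, then the following statements hold.
\begin{enumerate}
\item Every extension $u$ of $u_B$ satisfies $u\le u_\mu$.
\item If $n=2$ and $\mu_c=\mu$, then $c$ is normal.
\item $b$ commutes if and only if $u_b=u_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gl\in\T$ the vector $z+\gl\bar z$ is a multiple of a real vector, so $u$ and $u_\mu$ agree there. Hence
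\[
u(z)\le\int_\T u(z+\gl\bar z)\,dm=\iint\log|\ell_z+\gl\overline{\ell_z}|\,dm\,d\mu=u_\mu(z).
\]
For (2), we have $\int|x|^2d\mu_c=\tau(b_1^2+b_2^2)=\|c\|_2^2$. If $h=h^*$, then $e^{sh}ce^{-sh}$ has Brown measure $\mu_c$. So $\|e^{sh}ce^{-sh}\|_2^2$ has a minimum at $s=0$. Its derivative there is $2\tau(h(cc^*-c^*c))$, and so $c$ is normal. If $u_b=u_\mu$, then (2) applies to each pair $(b_i,b_j)$. The converse in (3) is clear.
\end{proof}

\begin{lemma}\label{rooted}
For any scale $B$, each symmetric extension $u$ of $u_B$ is a hyperbolic potential.
\end{lemma}

\begin{proof}
Clearly $u(1,0,\dots,0)=0$. Let $b$ have scale $B$, and take $R>\|b_\tv\|$ for all unit vectors $\tv$. Apply Lemma \ref{max}(1) to the single operator $b_\tv$ and the function $u(z_0,z_1\tv)$. It shows that $u_b(\gl,\tv)-u(\gl,\tv)$ is nonnegative on the connected set $\C\setminus[-R,R]$. This difference is superharmonic there and vanishes at real points, so it vanishes identically.
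\end{proof}

From now on $n=2$. Write $\ell_z(x)=z_0+z_+x+z_-\bar x$, where $z_\pm=(z_1\mp iz_2)/2$, and put
\[
z(\zeta,w)=(w,-(1+\zeta),-i(1-\zeta)),\qquad U(\zeta,w)=u(z(\zeta,w)).
\]
We define $U_b$ and $U_\mu$ in the same way. Then
\[
\ell_{z(\zeta,w)}(x)=w-x-\zeta\bar x,\qquad U_b(\zeta,w)=\log\Delta(w-c-\zeta c^*).
\]
The nonzero multiples of the vectors $z(\zeta,w)$ with $\zeta\in\D$ form the set $\{|z_+|>|z_-|\}$. Together with its conjugate, this set has full measure. So {\em a homogeneous, symmetric psh function $u$ is determined by $U$ on $\D\times\C$.}

\section{Approximation by Curves}

Fix a hyperbolic potential $u$ on $\C^3$, with constant $R$. For $\zeta\in\D$ the formula
\[
w=R(\gl+\zeta/\gl)
\]
maps $\{|\gl|>1\}$ conformally onto the exterior of the ellipse $\{x+\zeta\bar x:|x|\le R\}$. Let $O\subset\D\times\C$ be the union of these exteriors, so that $\gl$ is a holomorphic function on $O$. Off $O$ we give $|\gl|$ the value $1$. For $r\ge1$, each fiber of $\{|\gl|\le r\}$ is then a filled ellipse.

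\begin{lemma}\label{outer}
There is a holomorphic function $h$ on $\D^2$, with $\re h(\zeta,0)=0$, such that $U=\log|E|$ on $O$, where $E=R\gl\exp h(\zeta,1/\gl)$.
\end{lemma}

\begin{proof}
The function $V(\zeta,s)=u(R(1+\zeta s^2),-(1+\zeta)s,-i(1-\zeta)s)$ is psh on $\C^2$. We have $V(\zeta,0)=\log R$ and $V(\zeta,1/\gl)=U(\zeta,w)-\log|\gl|$.

If $\zeta=e^{2i\theta}$, then $z(\zeta,w)=2e^{i\theta}(e^{-i\theta}w/2,-\cos\theta,-\sin\theta)$, and $e^{-i\theta}w/2\notin[-R,R]$ when $|\gl|>1$. So $V(\zeta,\cdot)$ is harmonic on $\D\setminus\{0\}$. Being subharmonic and finite at $0$, it is harmonic on $\D$. Thus for $r<1$ the mean of $V$ over $\T\times r\T$ equals $V(0,0)$.

Torus means increase with each radius, so the torus average of $V$ is constant on $\D^2$. The Laplacian of $V$ is therefore a positive measure whose average is zero, and so it vanishes on $\D^2$. A harmonic psh function is pluriharmonic. Hence $V=\log R+\re h$.
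\end{proof}

We need three standard facts.

\smallskip
(a) Every psh function on $\C^2$ is a limit in $L^1_{\rm loc}$ of functions $k^{-1}\log|g|$, with $g$ entire and $k$ a positive integer \cite[Theorem 15.1.6]{H2}. Taking powers, we may assume $k\to\infty$.

(b) A sequence of psh functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$. If $U_k\to U$ in $L^1_{\rm loc}$ and the psh function $U$ is continuous on a compact set $\Sigma$, then $\limsup\max_\Sigma(U_k-U)\le0$ \cite[Theorem 4.1.9]{H2}.

(c) If $\varphi$ is psh on a pseudoconvex domain and $\alpha$ is a $\db$-closed $(0,1)$-form, then $\db v=\alpha$ has a solution with $\int|v|^2e^{-\varphi}(1+|y|^2)^{-2}dy\le\int|\alpha|^2e^{-\varphi}dy$, provided the right side is finite \cite[Theorem 4.4.2]{H1}.

\begin{theorem}\label{approx}
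Let $0<\delta<1/2$ and $X=\{|\zeta|<1-\delta/2\}$. There are monic polynomials $D_k(\zeta,w)$ in $w$, of degree $d_k$ and with coefficients holomorphic on $X$, such that
\begin{enumerate}
\item all zeros of $D_k$ lie in $\{|\gl|<1+2\delta\}$, and
\item $d_k^{-1}\log|D_k|\to U$ in $L^1_{\rm loc}(X\times\C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $Z=\{\zeta\in\overline X,\ |\gl|\le3\}$ and $\Sigma=Z\cap\{|\gl|\ge1+2\delta\}$. By (a), there are entire functions $g_k$, for $k$ in an infinite set, with $k^{-1}\log|g_k|\to U$. By (b), we can choose integers $l=l_k$ with $l\to\infty$, $l/k\to0$ and
\[
|g_k|\le(1+\delta)^l|E|^k\quad\text{on }\Sigma .
\]
Let $\chi$ be a smooth function of $|\gl|$ that is $0$ for $|\gl|\le1+\delta/2$ and $1$ for $|\gl|\ge1+\delta$. On $\D\times\C$ the form $\db\chi$ is bounded and has bounded support. By (c) there is $v_k$ with $\db v_k=E^k\gl^l\,\db\chi$ and
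\[
\int_{\D\times\C}|v_k|^2e^{-2kU}(1+|y|^2)^{-2}dy\le C(1+\delta)^{2l},
\]
where $C$ does not depend on $k$. On $\{|\gl|>1+\delta\}$ the function $v_k/E^k$ is holomorphic, so $|v_k|\le C(1+\delta)^l|E|^k$ on $\Sigma$.

The function $\Pi_k=\chi E^k\gl^l-v_k$ is holomorphic on $\D\times\C$, and $\int_Z|\Pi_k|^2e^{-2kU}\le C9^l$. Concavity of the logarithm gives
\[
\int_Z(k^{-1}\log|\Pi_k|-U)^+\le\frac1{2k}\int_Z\log(1+|\Pi_k|^2e^{-2kU})\longrightarrow0 .
\]
The mean of $\log|\Pi_k+\omega g_k|$ over $\omega\in\T$ is at least $\log|g_k|$. So we may pick $\omega\in\T$ such that $f_k=\Pi_k+\omega g_k$ satisfies $\int_Z\log|f_k|\ge\int_Z\log|g_k|$. The positive part of $k^{-1}\log|f_k|-U$ tends to $0$ in $L^1(Z)$, and its integral has nonnegative lower limit. Hence $k^{-1}\log|f_k|\to U$ in $L^1(Z)$.

For large $k$ we have
\[
\Big|\frac{f_k}{E^k\gl^l}-1\Big|\le C\Big(\frac{1+\delta}{1+2\delta}\Big)^l<1\quad\text{on }\Sigma .
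\]
So $f_k$ has no zeros on $\Sigma$, and by the argument principle $f_k(\zeta,\cdot)$ has $d_k=k+l$ zeros in $\{|\gl|<1+2\delta\}$. Let $D_k$ be the Weierstrass polynomial with these zeros. Then (1) holds.

The functions $d_k^{-1}\log|D_k|$ equal $\log|w|+O(1/|w|)$ uniformly for large $w$. By (b) they form a relatively compact set in $L^1_{\rm loc}(X\times\C)$. Let $U'$ be a limit point. Then $U'$ and $U$ have the same Laplacian in $w$. In the interior of $Z$ this holds because $f_k/D_k$ has no zeros. On $\{|\gl|>1+2\delta\}$ both Laplacians vanish. Also $U'-U\to0$ as $w\to\infty$, by Lemma \ref{outer}. Hence $U'=U$.
\end{proof}

\section{The Operators Attached to a Curve}

\begin{definition}
A {\bf curve} is a triple $(S,\Theta,W)$ of the following kind. $S$ is a relatively compact, smoothly bounded domain in an open Riemann surface. $\Theta$ and $W$ are holomorphic near $\overline S$, and on $\partial S$ we have $|\Theta|=1$ and $\Theta'\ne0$. The {\bf degree} $d$ of the curve is the degree of the proper map $\Theta:S\to\D$.
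\end{definition}

Fix a curve. Expressions such as $\int_S|W'|^2$ and $\int_S|\db f|^2$ are computed with respect to area in local coordinates, with $\db f$ read as $\partial f/\partial\bar z$. They do not depend on the coordinates.

Write $S=\D/\Gamma$, where $\Gamma$ is a free Fuchsian group with limit set $\Lambda$. The covering extends to a covering $\overline\D\setminus\Lambda\to\overline S$, and we identify functions on $\overline S$ with their lifts. The Poisson integral of $1_\Lambda$ is a harmonic function on $S$ that vanishes on $\partial S$, so $m(\Lambda)=0$. Let $\Omega$ be a fundamental set for $\Gamma$ in $\T\setminus\Lambda$ consisting of finitely many arcs.

Since $\Gamma$ is free, it lifts to $SU(1,1)$. So it acts unitarily on $L^2(\T)$ by the maps $f\mapsto(f\circ\gamma)(\gamma')^{1/2}$. This action preserves the Hardy space $H^2$ and identifies $L^2(\T)$ with $\ell^2(\Gamma)\otimes L^2(\Omega)$. Its commutant $\cM$ therefore has a faithful normal semifinite trace $\Tr$ such that
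\[
\|T\|_2^2=\Tr(T^*T)=\|T1_\Omega\|_{\rm HS}^2 ,
\]
where HS denotes the Hilbert--Schmidt norm. The algebra $\cM$ contains the multiplications by bounded functions on $\partial S$, the projection $P$ onto $H^2$, and $Q=1-P$.

A function $f$ is {\bf automorphic} if $f\circ\gamma$ is a unimodular constant times $f$ for each $\gamma\in\Gamma$.

\begin{lemma}\label{douglas}
If $f$ is smooth and automorphic on $\overline\D\setminus\Lambda$, then
\[
\|QfP1_\Omega\|_{\rm HS}^2\le\frac1\pi\int_S|\db f|^2 ,
\]
with equality when $f$ is harmonic.
\end{lemma}

\begin{proof}
The function $f$ is bounded. Let $h$ be the Poisson integral of its boundary values, and define $g\in H^2$ by $\bar g=Qf$. Both $h$ and $g$ are smooth on $\overline\D\setminus\Lambda$, the function $h$ is automorphic, and $h-\bar g$ is holomorphic. For smooth $k$ on $\T$ we have $QfPk=\bar gPk-P(\bar gk)$. So $QfP$ has kernel $(\bar g(\xi)-\bar g(\eta))/(1-\xi\bar\eta)$, and
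\begin{equation}\label{hs}
\|QfP1_\Omega\|_{\rm HS}^2=\int_\Omega\int_\T\frac{|g(\xi)-g(\eta)|^2}{|\xi-\eta|^2}\,dm(\xi)\,dm(\eta).
\end{equation}

Let $V$ be the Poisson integral of $|g|^2$, minus $|g|^2$. Each $g\circ\gamma$ is a unimodular multiple of $g$ plus a constant, so $V$ is a function on $\overline S$. For $\eta\in\Omega$,
\[
V(r\eta)=\int_\T|g(\xi)-g(\eta)|^2\frac{1-r^2}{|\xi-r\eta|^2}\,dm(\xi)-|g(r\eta)-g(\eta)|^2 .
\]
Dividing by $1-r$ and letting $r\to1$, we see that the inner integral in \eqref{hs} is $-\frac12\partial_nV(\eta)$, where $\partial_n$ is the outer normal derivative. The Laplacian of $V$ is $-4|g'|^2$. By Green's formula on $S$, the right side of \eqref{hs} equals $\frac1\pi\int_S|g'|^2=\frac1\pi\int_S|\db h|^2$.

Finally, the form $(f-h)\,dg$ is $\Gamma$-invariant and vanishes on $\partial S$. Stokes' theorem shows that $\db(f-h)$ is orthogonal to $\db h$. Hence $\int_S|\db h|^2\le\int_S|\db f|^2$.
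\end{proof}

For $p\in S$ let $I_p$ be a holomorphic function on $\D$ such that $-\log|I_p|$ is the Green function of $S$ with pole $p$. It is automorphic, smooth on $\overline\D\setminus\Lambda$ and unimodular on $\T\setminus\Lambda$. By an {\bf inner function of degree $k$} we mean a unimodular constant times a product $I_{p_1}\cdots I_{p_k}$, where $k\ge0$. If $I$ is such a function, then the projection $P_I=IP\bar I$ onto $IH^2$ belongs to $\cM$.

\begin{corollary}\label{inner}
If $I$ is an inner function and $g$ is smooth on $\overline S$, then
\[
\Tr(P-P_I)=\deg I\qquad\text{and}\qquad\|QgP_I\|_2^2\le\frac1\pi\int_S|I|^2|\db g|^2 .
\]
\end{corollary}

\begin{proof}
We have $P-P_I=IQ\bar IP$. So by Lemma \ref{douglas} and Green's formula,
\[
\Tr(P-P_I)=\frac1\pi\int_S|I'|^2=\frac1{2\pi}\int_{\partial S}\partial_n\log|I|=\deg I .
\]
For the inequality, note that $QgP_I1_\Omega=Q(gI)P1_\Omega\bar I$ and apply Lemma \ref{douglas} to $gI$.
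\end{proof}

The function $\Theta$ is inner of degree $d$. Put
\[
e=P-P_\Theta,\qquad M=e\cM e,\qquad\tau=d^{-1}\Tr .
\]
Multiplication by $\Theta$ is a shift on $H^2=\bigoplus_{k\ge0}\Theta^keH^2$. Hence, for $\zeta\in\D$,
\[
J_\zeta=(1-|\zeta|^2)^{1/2}(1-\bar\zeta\Theta)^{-1}e
\]
is a partial isometry in $\cM$ from $eH^2$ onto $H^2\ominus(\Theta-\zeta)H^2$. Define
\[
A(\zeta)=J_\zeta^*WJ_\zeta\in M .
\]
The range of $J_\zeta$ is invariant under $P\overline W$, so
\begin{equation}\label{inter}
P\overline\Theta J_\zeta=\bar\zeta J_\zeta,\qquad P\overline WJ_\zeta=J_\zeta A(\zeta)^* .
\end{equation}

\begin{theorem}\label{model}
The function $A$ is holomorphic on $\D$ and $\|A(\zeta)\|\le\max_{\overline S}|W|$. Moreover, the following statements hold.
\begin{enumerate}
\item If $p_1,\dots,p_d$ are the zeros of $\Theta-\zeta$, then
\[
\log\Delta(w-A(\zeta))=\frac1d\sum_j\log|w-W(p_j)| .
\]
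\item $\|A(\zeta)-A(0)-\zeta A(0)^*\|\le(1-|\zeta|)^{-1}\max_{\partial S}|W-\Theta\overline W|$.
\end{enumerate}
\end{theorem}

\begin{proof}
The norm bound is clear. Put $A_k=e\overline\Theta{}^kWe$ for $k\in\mathbb Z$. Then $A_k=0$ for $k<0$. Expanding the Poisson kernel $(1-|\zeta|^2)|1-\bar\zeta\Theta|^{-2}$ gives $A(\zeta)=\sum_{k\ge0}A_k\zeta^k$. Also
\[
e\overline\Theta{}^k(W-\Theta\overline W)e=A_k-A_{1-k}^* .
\]
So $A_1-A_0^*$ and the $A_k$ with $k\ge2$ have norm at most $\max_{\partial S}|W-\Theta\overline W|$. This proves (2).

Next put $H_j=I_{p_1}\cdots I_{p_j}H^2$. Then $H_0=H^2$, $H_d=(\Theta-\zeta)H^2$ and $(W-W(p_j))H_{j-1}\subset H_j$. By Corollary \ref{inner}, the projection onto $H_{j-1}\ominus H_j$ has trace $1$. So $A(\zeta)$ is triangular with respect to $d$ projections of trace $1/d$ in $M$, with scalar diagonal entries $W(p_j)$. This proves (1).
\end{proof}

\section{Small Singular Values}

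We keep the notation of \S4. For $y=(\zeta,w)\in\D\times\C$ and $s>0$ put
\[
\cN(y,s)=\tau\big(1_{[0,s]}(|w-A(\zeta)|)\big).
\]
This section is devoted to the following estimate.

\begin{theorem}\label{wegner}
Let $0<\rho<1$, $L>0$ and $Y=\{|\zeta|\le\rho,\ |w|\le L\}$. There is a constant $C$, depending only on $\rho$ and $L$, such that every curve with $|W|\le L$ on $S$ satisfies
\[
\int_Y\cN(y,s)\,dy\le Cs^{2/7}\qquad(s>0).
\]
\end{theorem}

Throughout the proof, $C$ denotes constants that depend only on $\rho$ and $L$. Write $\Phi=(\Theta,W)$ and, for $y\in Y$, write $F=(F_1,F_2)=\Phi-y$. Put $S'=\{|\Theta|\le(1+\rho)/2\}\subset S$. The plan is to show that small singular values come from the part of $S$ where $F$ is small, and then to damp that part with an inner function of low degree.

\begin{lemma}\label{area}
We have $\int_{S'}|\Phi'|^2\le Cd$.
\end{lemma}

\begin{proof}
First, $\int_S|\Theta'|^2=\pi d$. Second, Green's formula gives
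\[
4\int_S(1-|\Theta|^2)|W'|^2=\int_{\partial S}|W|^2\partial_n|\Theta|^2-4\int_S|W|^2|\Theta'|^2\le4\pi dL^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{koszul}
If $y\in Y$, $0<r<1-\rho$ and $I$ is any inner function, then
\[
\cN(y,s)\le C\Big(\frac{\deg I}d+\frac1{r^4d}\int_{\{|F|\le2r\}}|I|^2|\Phi'|^2+\frac{s^2}{r^4}\Big).
\]
\end{lemma}

\begin{proof}
Let $q=J_\zeta1_{[0,s]}(|(w-A(\zeta))^*|)J_\zeta^*$. This is a projection in $\cM$ with $q\le P$. Since $M$ is finite, $\|q\|_2^2=d\cdot\cN(y,s)$. By \eqref{inter},
\begin{equation}\label{small}
P\bar F_1q=0,\qquad\|P\bar F_2q\|\le s .
\end{equation}

Fix a smooth function $\psi:\C\to[0,1]$ that equals $1$ on $\frac12\D$ and has support in $\D$. Put $\psi_i=\psi(F_i/r)$. Below, a quotient is understood to be $0$ where its numerator vanishes. Since $\db$ is surjective on an open Riemann surface \cite[Theorem 25.6]{Fo}, there is a smooth function $\beta$ on $\overline S$ with
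\[
\db\beta=\frac{1-\psi_2}{F_2}\,\frac{\db\psi_1}{F_1}.
\]
Define
\[
g_1=\frac{1-\psi_1}{F_1}+F_2\beta,\qquad g_2=\frac{\psi_1(1-\psi_2)}{F_2}-F_1\beta .
\]
Then $\db g_1=-\psi_2\,\db\psi_1/F_1$ and $\db g_2=-\psi_1\,\db\psi_2/F_2$. Thus $\db g_i$ is supported in $\{|F|\le2r\}$ and $|\db g_i|\le Cr^{-2}|\Phi'|$. Also $\db\beta$ is supported in $\{|F_1|\le r\}$ and $|\db\beta|\le Cr^{-3}|\Theta'|$. The integral of $|\Theta'|^2$ over $\{|F_1|\le r\}$ is $\pi r^2d$. So Corollary \ref{inner} gives
\begin{equation}\label{hank}
\|Qg_iP_I\|_2^2\le\frac C{r^4}\int_{\{|F|\le2r\}}|I|^2|\Phi'|^2,\qquad\|Q\beta P_I\|_2^2\le\frac{Cd}{r^4}.
\end{equation}

On $\partial S$ we have $\psi_1=0$, so there $g_1F_1+g_2F_2=1$ and $g_2=-F_1\beta$. Inserting $1=P+Q$ and using \eqref{small}, we get
\[
P_Iq=P_I\bar g_1Q\bar F_1q+P_I\bar g_2Q\bar F_2q-P_I\bar\beta\bar F_1P\bar F_2q .
\]
Since $P\bar F_iQ=0$, we have $P\bar F_1P\bar F_2q=P\bar F_2P\bar F_1q=0$. So the last term equals $-P_I\bar\beta Q\bar F_1P\bar F_2q$. Writing $q=(P-P_I)q+P_Iq$, we obtain
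\[
\|q\|_2\le(\deg I)^{1/2}+C\|Qg_1P_I\|_2+C\|Qg_2P_I\|_2+2s\|Q\beta P_I\|_2 .
\]
Now square and use \eqref{hank}.
\end{proof}

We choose $I$ at random. Fix $0<\eta\le(1-\rho)/2$. Let $a$ range over the unit sphere of $\C^2$, with invariant probability measure $da$, and write $a\cdot F=a_1F_1+a_2F_2$. Let $I_{a,y}$ be the product of the $I_p$ over the zeros $p$ of $a\cdot F$ in the compact set $\{|F|\le\eta\}\subset S'$, counted with multiplicity.

We ignore the pairs $(a,y)$ for which $a\cdot F\equiv0$. They form a null set when either variable is fixed. Elsewhere $\deg I_{a,y}$ and $|I_{a,y}(p)|$ are semicontinuous, by Hurwitz's theorem, and hence measurable.

\begin{lemma}\label{random}
The following statements hold.
\begin{enumerate}
\item For each $a$, we have $\int_Y\deg I_{a,y}\,dy\le C\eta^2d$.
\item For each $y\in Y$ and $p\in S$, we have $\int|I_{a,y}(p)|^2\,da\le2|F(p)|/\eta$.
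\end{enumerate}
\end{lemma}

\begin{proof}
For (1), integrate first over a complex line $a\cdot y=\xi$. A point $p\in S'$ with $a\cdot\Phi(p)=\xi$ is counted only when $y$ lies in the disc of radius $\eta$ about $\Phi(p)$ in this line. Integrating over $\xi$ and using the area formula, we get the bound $\pi\eta^2\int_{S'}|a\cdot\Phi'|^2$. Now apply Lemma \ref{area}.

For (2) we may assume that $p$ lies in $G=\{|F|<\eta\}$. Let $\omega$ be harmonic measure for $p$ on $\partial G$. It does not depend on $a$. The function $|I_{a,y}|/|a\cdot F|$ is continuous and subharmonic near $\overline G$, and $|I_{a,y}|\le1$. Hence
\[
|I_{a,y}(p)|^2\le|I_{a,y}(p)|\le|F(p)|\int_{\partial G}\frac{d\omega}{|a\cdot F|}.
\]
On $\partial G$ we have $|F|=\eta$. Since $|a_1|^2$ is uniformly distributed on $[0,1]$, it follows that $\int|a\cdot F|^{-1}da=2/\eta$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wegner}]
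Put $\eta=s^{1/7}$ and $r=\eta^3$. Since $\cN\le1$, we may assume that $\eta\le(1-\rho)/2$, and then $2r<\eta$. Apply Lemma \ref{koszul} with $I=I_{a,y}$ and integrate over $a$ and $y$.

By Lemma \ref{random}(1), the first term contributes at most $C\eta^2$. In the second term only points $p\in S'$ occur, and each occurs for a set of $y$ of volume at most $Cr^4$. By Lemmas \ref{random}(2) and \ref{area}, this term contributes at most $Cr/\eta$. Hence
\[
\int_Y\cN(y,s)\,dy\le C\Big(\eta^2+\frac r\eta+\frac{s^2}{r^4}\Big)=3Cs^{2/7}.\qedhere
\]
\end{proof}

\section{Determinants and Commutativity}

\begin{proof}[Proof of Theorem \ref{A}]
The potential of a pair is hyperbolic by Lemmas \ref{laws} and \ref{rooted}. Conversely, let $u$ be a hyperbolic potential on $\C^3$.

Take $\delta_j\to0$. For each $j$ choose one polynomial $D_j$, of degree $d_j$, from Theorem \ref{approx} with $\delta=\delta_j$, in such a way that $d_j^{-1}\log|D_j|\to U$ in $L^1$ on each compact subset of $\D\times\C$. Choose $\rho_j\in(1-\delta_j,1-\delta_j/2)$ so that the normalization of the zero set of $D_j$ has no branch point over $|\zeta|=\rho_j$. Since $\rho_j\to1$,
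\[
U_j(\zeta,w):=d_j^{-1}\log|D_j(\rho_j\zeta,w)|\longrightarrow U\quad\text{in }L^1_{\rm loc}(\D\times\C).
\]

The part of the normalization over $|\zeta|<\rho_j$ has finitely many components, which we repeat according to their multiplicity in $D_j$. Each is a curve, with $\Theta=\zeta/\rho_j$ and $W=w$, and their degrees add up to $d_j$. On each of them $|W|\le3R$. If $|\Theta|=1$ and $w=R(\gl+\rho_j\Theta/\gl)$, then
\[
w-\Theta\bar w=R(|\gl|^2-\rho_j)(1/\bar\gl-\Theta/\gl).
\]
Since $|w-\Theta\bar w|$ is convex in $w$, its maximum on a filled ellipse is attained on the boundary. So part (1) of Theorem \ref{approx} gives
\[
|W-\Theta\overline W|\le2R\big((1+2\delta_j)^2-\rho_j\big)
\]
on the boundary of each curve. The right side tends to $0$.

Form the direct sum of the models of Theorem \ref{model}, weighting the traces in proportion to the degrees. We obtain $(M_j,\tau_j)$ and holomorphic functions $A_j:\D\to M_j$ with $\|A_j\|\le3R$. With $c_j=A_j(0)$, they satisfy
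\[
\log\Delta(w-A_j(\zeta))=U_j(\zeta,w),\qquad\|A_j(\zeta)-c_j-\zeta c_j^*\|\to0\quad(\zeta\in\D).
\]
Let $c=b_1+ib_2$ be the element $(c_j)$ of the tracial ultraproduct of the $M_j$ along a free ultrafilter. We show that $U_b=U$ on $\D\times\C$.

Fix $Y$ as in Theorem \ref{wegner}, with $L\ge3R$. For $\eps>0$ put
\[
U_j^\eps(\zeta,w)=\tfrac12\tau_j\big(\log(|w-A_j(\zeta)|^2+\eps^2)\big),
\]
and define $U_b^\eps$ in the same way from $c+\zeta c^*$. The function $\cN_j$ of $A_j$ is a weighted average of those of the curves, so it satisfies the bound of Theorem \ref{wegner}. By the spectral theorem,
\[
U_j^\eps(y)-U_j(y)=\int_0^\infty\cN_j(y,s)\frac{\eps^2\,ds}{s(s^2+\eps^2)} .
\]
Hence $\|U_j^\eps-U_j\|_{L^1(Y)}\le C\eps^{2/7}$ for all $j$.

For fixed $\eps$, the functions $U_j^\eps$ are equicontinuous on $Y$, and they converge pointwise to $U_b^\eps$ along the ultrafilter. So they converge uniformly along it, and
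\[
\|U_b^\eps-U\|_{L^1(Y)}\le C\eps^{2/7}.
\]
Letting $\eps\downarrow0$ gives $U_b=U$ almost everywhere on $Y$. Since $Y$ is arbitrary and both functions are psh, $U_b=U$ on $\D\times\C$. As noted at the end of \S2, this implies $u_b=u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The potential of a pair with scale $B$ is a symmetric extension of $u_B$, by Lemma \ref{laws}. Conversely, a symmetric extension is hyperbolic by Lemma \ref{rooted}, so it is the potential of some pair by Theorem \ref{A}. That pair has scale $B$ by Lemma \ref{laws}. This proves (1).

Suppose $B$ is a zonoid, with measure $\mu$, and $u_B$ has only one extension. Then $u_b=u_\mu$ for every $b$ with scale $B$, and $b$ commutes by Lemma \ref{max}(3). This argument works for every $n$.

Now suppose $B$ forces commutativity. Then $B$ is a zonoid by Lemma \ref{zonoid}, and every pair with scale $B$ has potential $u_\mu$. If $u$ is any extension of $u_B$, then $\frac12(u(z)+u(\bar z))$ is a symmetric extension, so it equals $u_\mu$ by (1). Both $u(z)$ and $u(\bar z)$ are at most $u_\mu(z)$, by Lemma \ref{max}(1). Hence $u=u_\mu$.
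\end{proof}

\section{Closed Curves in the Spectrum}

It remains to prove Theorem \ref{C}. Let $B$, $\mu$ and $K$ be as in that Theorem, so that $\mu$ is the measure of $B$ and $K$ is its support. We give the two main steps as Lemmas.

\begin{lemma}\label{loop}
If $\mu$ dominates $\kappa$ times arc length on a $C^2$ Jordan curve $J$, where $\kappa>0$, then $u_B$ has an extension other than $u_\mu$.
\end{lemma}

\begin{proof}
For $(\zeta,w)\in\D\times\C$, say that $(\zeta,w)$ {\bf lies over} the unique point $x$ with $w=x+\zeta\bar x$. Let $G$ be the interior of $J$. Choose $r_0>0$ so that, for each $\xi\in J$, the closed disc of radius $r_0$ tangent to $J$ at $\xi$ from outside does not meet $G$. Let $\sigma_\xi$ be normalized arc length on its boundary, and put $H_\xi=U_{\sigma_\xi}-\log r_0$. By Jensen's formula, $H_\xi$ vanishes over this disc and is positive and pluriharmonic over its complement. (After a translation it is the function $\log|\gl|$ of \S3, with $R=r_0$.) Define
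\[
v(\zeta,w)=\min\Big(1-|\zeta|,\ \min_{\xi\in J}H_\xi(\zeta,w)\Big)
\]
over $G$, and $v=0$ elsewhere. Then $v$ is continuous, $0\le v\le H_\xi$ for every $\xi$, and over $G$ the function $-v$ is negative and psh.

Fix $0<\eps<2\pi r_0\kappa$. We claim that $U_\mu-\eps v$ is psh on $\D\times\C$. It suffices to check the submean inequality on small circles in a complex line, centered at a point $(\zeta,w)$ over some $\xi\in J$. Let the line have direction $(\zeta',w')$, and write
\[
\ell(x)=w-x-\zeta\bar x,\qquad\ell'(x)=w'-\zeta'\bar x .
\]
If $\ell'(\xi)=0$, then the line lies over $\xi$ and $v$ vanishes on it. So assume $\ell'(\xi)\ne0$. For a probability measure $\sigma$, the mean of $U_\sigma$ on the circle with parameter radius $s$ exceeds its value at the center, when that value is finite, by
\[
\int\log^+(s|\ell'|/|\ell|)\,d\sigma .
\]
Let $T$ be a unit tangent to $J$ at $\xi$, and put $a=|\ell'(\xi)|/|T+\zeta\overline T|$. On $J$ and on the tangent circle we have $|\ell'|/|\ell|=(a+o(1))/|\theta|$, where $\theta$ is arc length from $\xi$. So with respect to arc length on either curve, the integral above is $2as+o(s)$. The mean of $U_\mu$ therefore exceeds its central value by at least $2\kappa as+o(s)$. The mean of $v$ is at most that of $H_\xi$, which is $as/(\pi r_0)+o(s)$. This proves the claim.

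Now regard $v$ as a function on $\C^3\setminus\{0\}$ that is invariant under conjugation and nonzero scalar multiplication, and that vanishes where $|z_+|=|z_-|$. It vanishes near any $z$ for which $\ell_z$ has no zero in $\overline G$. Together with the bound $v\le1-|\zeta|$, this shows that $v$ is continuous. Put $u=u_\mu-\eps v$ and $u(0)=-\infty$. Let $\C\R^3$ denote the set of multiples of real vectors. If $|z_+|=|z_-|$ and $z\notin\C\R^3$, then $\ell_z$ has no zero in the plane. Hence $u$ is psh off $\C\R^3$.

If $z,z',\bar z'$ are linearly independent, then the line $z+\C z'$ meets $\C\R^3$ at most once. Otherwise the span of $z$ and $z'$ would be closed under conjugation. On this line $u$ is subharmonic off one point. At that point it is the limit of its circular means, because $v$ is continuous. So $u$ is subharmonic on the whole line. Thus the distributional Levi form of $u$ is nonnegative in a dense set of directions $z'$, and hence in all directions. As $u$ is everywhere the limit of its means over small balls, it is psh. It is an extension of $u_B$, and $u\ne u_\mu$.
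\end{proof}

For the opposite direction we use the fact that a connected open set $G\subset\C$ is non-thin at each point $\xi$ of its closure \cite[Theorem 3.8.3]{Ra}. That is, $f(\xi)=\limsup_{G\ni x\to\xi}f(x)$ for every subharmonic $f$. So two subharmonic functions on $\C$ that agree on $G$ agree on $\overline G$.

\begin{lemma}\label{hopf}
Let $b'$ be any pair with scale $B$. Write $f=U_\mu(0,\cdot)$ and $f_0=U_{b'}(0,\cdot)$. Then the following statements hold.
\begin{enumerate}
\item On each component of $\C\setminus K$, either $f_0=f$ or $f_0<f$ everywhere. On the unbounded component $f_0=f$.
\item Let $J$ be a $C^2$ Jordan curve, and suppose that near $J$ the set $K$ is contained in $J$. If, near $J$, we have $f_0=f$ on one side and $f_0<f$ on the other, then $\mu$ dominates a positive multiple of arc length on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{max}(1), $f_0\le f$. The difference $f-f_0$ is superharmonic off $K$. It is harmonic near $\infty$, with value $0$ there. So (1) follows from the minimum principle.

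In (2), Hopf's lemma shows that near $J$, on one side, $f-f_0$ is at least a positive constant times the distance to $J$. Hence there is $\kappa>0$ such that, for all $\xi\in J$ and small $s$, the mean of $f-f_0$ on the circle $|x-\xi|=s$ is at least $\kappa s$. Also $f_0(\xi)=f(\xi)$, by non-thinness of the other side.

Suppose that $\limsup_{r\to0}\mu\{|x-\xi|\le r\}/r<\kappa$ for some $\xi\in J$. Then $f(\xi)$ is finite, and for small $s$ the mean of $f$ on the circle is
\[
f(\xi)+\int_0^s\mu\{|x-\xi|\le r\}\,\frac{dr}r<f(\xi)+\kappa s .
\]
The mean of $f_0$ is at least $f_0(\xi)=f(\xi)$, and we have a contradiction. So the upper one-dimensional density of $\mu$ is bounded below on $J$ by a positive constant. By the density theorem \cite[Theorem 6.9]{Ma}, $\mu$ dominates a positive multiple of arc length on $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $b'$, $f$ and $f_0$ be as in Lemma \ref{hopf}. The functions $f$ and $f_0$ are the logarithmic potentials of $\mu$ and of the Brown measure of $b_1'+ib_2'$. So if $f_0=f$, then $b'$ commutes, by Lemma \ref{max}(2).

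In (1), Lemma \ref{hopf}(1) shows that $f_0=f$ on the dense connected open set $\C\setminus K$. Hence $f_0=f$ everywhere, and $b'$ commutes.

Part (2) follows from Lemma \ref{loop} and Theorem \ref{B}. It also gives one direction of (3).

For the other direction, suppose that $b'$ does not commute. The given curves have zero area, so $f_0<f$ on some component of the complement of their union. On the unbounded component $f_0=f$. Hence one of the curves separates a component on which $f_0=f$ from a component on which $f_0<f$. By Lemma \ref{hopf}(2), $\mu$ dominates a positive multiple of arc length on that curve.
\end{proof}

\end{document}
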